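\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\area}{area}

\begin{document}
\title[The Bernstein problem in periodic media]
{Failure of the Bernstein theorem for periodic Riemannian metrics in dimension four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq4$ a smooth periodic conformally flat metric on $\bR^n$ is constructed that has a complete area-minimizing hypersurface contained in no slab. A similar example is given for the Allen--Cahn equation with the usual Laplacian and a periodic potential.
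\end{abstract}

\maketitle

\section{Introduction}

This article shows that the Bernstein theorem for area-minimizing hypersurfaces breaks down in dimension four once the Euclidean metric is multiplied by a suitable smooth periodic factor. The hypersurface we construct stays in a narrow conical neighborhood of the cone
\begin{equation}\label{cone}
|x_1|+|x_2|=|x_3|+|x_4|.
\end{equation}
We also construct minimal solutions of a periodic semilinear equation $\Delta u=f(x,u)$ whose interfaces behave in the same way.

The problem originates in Hedlund's theorem \cite{He}: for any periodic metric on $\bR^2$, every complete minimizing geodesic lies in a strip. In higher dimensions one has existence results. Every hyperplane is within bounded distance of some minimizing hypersurface (see \cite{CL}, \cite{AB}, and \cite{Mos}, \cite{Ba} for the nonparametric theory). The analogue of Hedlund's theorem would be a positive answer to the following question.

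\smallskip
(Q) For a periodic Riemannian metric on $\bR^n$, does every area-minimizing boundary lie within bounded distance of a hyperplane?
\smallskip

For the Euclidean metric the answer is positive if $n\leq7$ \cite{Si} and negative if $n\geq8$ \cite{BDG}. So the question concerns $3\leq n\leq7$, and we know of no earlier answer in any of these dimensions. We answer it negatively for $4\leq n\leq7$. The case $n=3$ is not decided here.

There is a parallel question for functionals
\begin{equation}\label{model}
\int\big(\tfrac12|\nabla u|^2+W(x,u)\big)\,dx
\end{equation}
with $W$ periodic in all variables. Moser \cite{Mos} proved that minimal solutions which do not cross their integer translates differ from linear functions by bounded ones, and Bangert \cite{Ba} asked about the converse. For \eqref{model} this is studied in \cite{FV2}, with emphasis on $W$ independent of $x$; see also \cite{JV}. For the usual Allen--Cahn potential, bounded minimizers are one-dimensional if $n\leq7$ \cite{Sa}, and need not be if $n\geq8$ \cite{LWW}. We show that, for \eqref{model} with periodic dependence on $x$, the converse fails for all $n\geq4$.

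The closest earlier results concern energies with non-Euclidean dependence on the normal or on the gradient. Morgan \cite{Mor} found an elliptic integrand for which the cone over the Clifford torus in $\bR^4$ is minimizing. Mooney and Yang \cite{MY} settled the anisotropic Bernstein problem for graphs. Starting from their foliation, Lu, Wang, Wei, and Wu \cite{LWWW} constructed nonplanar stable solutions of anisotropic Allen--Cahn equations in $\bR^4$. Thus for general integrands a loss of rigidity in dimension four is known. For Riemannian area, however, every problem with frozen coefficients is rigid up to dimension seven, and the effect must come from the oscillation of the medium.

It does not suffice to make the homogenized surface tension close to Morgan's integrand. A small error at a large scale grows, relative to the scale, as one approaches the vertex, and may remove the interface from a large ball. Moreover, homogenized surface tensions generally have corners in rational directions (\cite{AB}, \cite{CGN}, \cite{FM}), which prevents linearization.

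Our construction makes use of these corners. The medium pins the flat faces of \eqref{cone} at integer heights. We prove that the portion of a face over which the interface has moved up by even one lattice step stays small at all scales. The proof compares the minimizer with a truncated lattice translate of itself. Averaging over translates of the truncating barrier then gains one power of the scale in the error, which is the precision needed to detect a single step.

Several ingredients are classical. Media with cheap channels go back to \cite{He}, and comparison with integer translates is basic in \cite{Mos}, \cite{Ba}. One-sided calibrations of cones appear in \cite{DP}. We also use the Modica--Mortola inequality \cite{Mod} and polarization \cite{BS}.

\section{The setting and the main results}

``Periodic'' always means periodic with period one in each variable. We write $a\wedge b$ and $a\vee b$ for the minimum and the maximum, $B_r(x)$ for open balls, and $B_r=B_r(0)$. A slab is the region between two parallel hyperplanes. For $x\in\bR^4$ put
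$$
g(x)=|x_1|+|x_2|-|x_3|-|x_4|.
$$

For a smooth periodic $\gamma>0$ and a set $\Omega\subset\bR^n$ of locally finite perimeter let
$$
P_\gamma(\Omega;B)=\int_{B\cap\partial^*\Omega}\gamma\,d\mathcal H^{n-1}.
$$
This is the area of the boundary in the metric $\gamma^{2/(n-1)}|dx|^2$. For a smooth periodic $W(x,t)$ and $\lambda>0$ let
$$
J_\lambda(u;B)=\int_B\Big(\frac1{2\lambda}|\nabla u|^2+\lambda W(x,u)\Big)dx.
$$
Up to a constant factor this is \eqref{model} with potential $\lambda^2W$.

\begin{definition}
A set $\Omega$ is \emph{minimal} if $P_\gamma(\Omega;B)\leq P_\gamma(\Omega';B)$ whenever $B$ is a ball and $\Omega'$ coincides with $\Omega$ outside a compact subset of $B$. A function $u$ is \emph{minimal} if $J_\lambda(u;B)\leq J_\lambda(u+\phi;B)$ for all balls $B$ and $\phi\in H^1_0(B)$.
\end{definition}

The first result answers (Q).

\begin{theorem}\label{geom}
Let $\theta\in(0,1)$. There exist a smooth periodic function $\gamma$ on $\bR^4$ with $1\leq\gamma\leq5$, a number $r_0$, and a minimal open set $\Omega$ with smooth boundary such that
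\begin{equation}\label{trap}
\{g<-\theta|x|-r_0\}\subset\Omega\subset\{g\leq\theta|x|+r_0\}.
\end{equation}
No connected component of $\partial\Omega$ is contained in a slab. For each $k\in\bZ^4\setminus\{0\}$, neither of the sets $\Omega$, $\Omega+k$ contains the other.
\end{theorem}

In Section \ref{secgeom} we derive this from the second result by letting $\lambda\to\infty$.

\begin{theorem}\label{pde}
Let $\theta\in(0,1)$. There exist a smooth periodic function $W\geq0$ on $\bR^4\times\bR$, vanishing exactly for $t\in\bZ$, and numbers $r_0,\lambda_0$ with the following property. For each $\lambda\geq\lambda_0$ the functional $J_\lambda$ has a smooth minimal function $u:\bR^4\to[0,1]$, even in each variable, such that
\begin{equation}\label{trapu}
\begin{aligned}
u&\leq1/2\quad\text{on }\{g\geq\theta|x|+r_0\},\\
u&\geq1/2\quad\text{on }\{g\leq-\theta|x|-r_0\}.
\end{aligned}
\end{equation}
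For each $k\in\bZ^4\setminus\{0\}$ the function $u(\cdot+k)-u$ changes sign.
\end{theorem}

The proof is completed in Section \ref{secpde}. Its main step is the conditional estimate of Section \ref{seccond}.

\begin{remark}
Both examples extend to $n>4$. Regard $\gamma$, $W$, and $u$ as independent of $x_5,\dots,x_n$, and replace $\Omega$ by $\Omega\times\bR^{n-4}$. Minimality follows by restricting a competitor to four-dimensional slices and discarding its derivatives in the new variables.
\end{remark}

From now on $n=4$. We fix $\varepsilon\in(0,1/100)$, smaller than a suitable absolute constant. The letters $N$ and $c$ denote positive \emph{absolute} constants. In particular, they do not depend on $\varepsilon$ or $\lambda$. The open $\delta$-neighborhood of a set $A$ is denoted by $A^\delta$, and
$$
s(x)=x_1+x_2-x_3-x_4,\qquad y=(x_2,x_3,x_4),\qquad Tw(x)=w(x+e_1).
$$

\section{The medium and its calibrations}

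Consider the unit vectors
$$
\nu=\tfrac12(1,1,-1,-1),\qquad \tau=\tfrac12(1,1,1,1),
$$
$$
\nu_+=\tfrac12(1,1,-\tfrac15,-\tfrac75),\qquad
\nu_-=\tfrac12(1,1,-\tfrac75,-\tfrac15).
$$
We have $\tau\cdot\nu=0$, $\nu\cdot\nu_\pm=9/10$, and $\tau\cdot\nu_\pm=1/10$.

Let $\mathcal G$ be the finite group generated by sign changes of the coordinates, the exchange of $x_1$ and $x_2$, and the map $\iota(x)=(x_3,x_4,x_1,x_2)$. Let $\cN$ be the union of the orbits of $\nu$ and $\nu_+$. Denote by $\cP$ the locally finite family of hyperplanes that meet $\bZ^4$ and have normals in $\cN$. Its members $\{s=j\}$, $j\in\bZ$, are called \emph{facets}.

For $m\in\cN$, the numbers $|m_1+m_2|$ and $|m_3+m_4|$ belong to $\{0,3/5,4/5,1\}$. Hence, for $m\in\cN\setminus\{\pm\nu\}$,
\begin{equation}\label{normals}
|\nu\cdot m|\leq\tfrac9{10},\qquad
|(\nu+\tau)\cdot m|\leq
\begin{cases}1&\text{always},\\ 4/5&\text{if }m_1\ne m_2.\end{cases}
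\end{equation}

Add to $\cP$ the hyperplanes $\{x_l=j\}$, $j\in\bZ$, and let $\Sigma$ be the union of the intersections of two different members of the enlarged family. Put
$$
\Gamma=(\Sigma+\bR\tau)\cup\{s\in\bZ\},\qquad
\Gamma_*=\bigcup_{P\in\cP}P\ \cup\ \bigcup_p(\Sigma+\bR p),
$$
where $p$ runs through $\tau$, $e_1$, $e_1-e_2$, $e_1+e_3$, $e_1+e_4$, $e_2+e_3$.

Modulo $\bZ^4$, the set $\Gamma_*$ is a finite union of translates of tori of dimension at most three. We can therefore fix $\delta\in(0,\varepsilon)$ so that the exceptional set
$$
\Lambda=\Gamma_*^{2\delta}
$$
has measure at most $\varepsilon$ in the unit cube. Its subset $\Gamma^{2\delta}$ is invariant under translations along $\tau$. Consequently, for every unit ball $B$ and every hyperplane $P$ whose unit normal $m$ satisfies $|\tau\cdot m|\geq1/10$,
\begin{equation}\label{small}
|\Lambda\cap B|\leq N\varepsilon,\qquad
\area(\Gamma^{2\delta}\cap P\cap B)\leq N\varepsilon.
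\end{equation}

Choose a smooth periodic function $\rho$, constant along $\tau$, with $0\leq\rho\leq1-\varepsilon$, such that $\rho=0$ in $\Gamma^{\delta/2}$ and $\rho=1-\varepsilon$ outside $\Gamma^\delta$. The fields
$$
\zeta^0=\nu,\qquad\zeta^1=\nu+\rho\tau
$$
are divergence free. We now modify them so that their length is at most one near the hyperplanes of $\cP$.

\begin{lemma}\label{fields}
There exist $\eta\in(0,\delta)$ and smooth periodic divergence-free fields $\xi^0,\xi^1$ such that, for $i=0,1$:

(a) $|\xi^i|\leq4$, and $\xi^i=\zeta^i$ whenever one of the coordinates is an integer;

(b) $\xi^i=\nu$ within distance $2\eta$ of the facets;

(c) if $P\in\cP$ is not a facet and $m$ is its unit normal, then
$$
|\xi^i|\leq1\ \text{ in }P^{2\eta},\qquad
|\xi^i-(\zeta^i\cdot m)m|\leq\varepsilon\ \text{ in }P^{2\eta}\setminus\Sigma^\delta.
$$
\end{lemma}

\begin{proof}
In this proof the constants in $O(\cdot)$ may depend on $\varepsilon$ and $\delta$. For constant vectors $p,p'$ the field
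$$
[f;p,p']=(p\cdot\nabla f)p'-(p'\cdot\nabla f)p
$$
is divergence free. Take a smooth periodic $\kappa$ with values in $[0,1]$, equal to zero in $\Sigma^{\delta/8}$ and to one outside $\Sigma^{\delta/4}$. For small $\mu>0$ take an odd $\beta\in C_0^\infty(-\mu,\mu)$ with $|\beta'|\leq1$ and $\beta(t)=t$ near zero.

Let $P\in\cP$ not be a facet, let $m$ be its unit normal, and let $d$ be the signed distance to $P$, so that $\nabla d=m$. Put $a=\nu\cdot m$ and $p=m-a\nu$. Then $p\perp\nu$ and $|p|^2=p\cdot m=1-a^2\geq c$. Let $\pi$ be the projection onto $P$ along $p$, and let $k=\kappa\circ\pi$. Define
$$
X_P^i=[\beta(d)k;m,\nu]+i[\beta(d)\rho;m,\tau],\qquad
\xi^i=\zeta^i-\sum_PX^i_P.
$$

For small $\mu$, the support of $X_P^i$ lies in $P^\mu\setminus\Sigma^{\delta/10}$. After decreasing $\mu$, it is farther than $\mu$ from every other hyperplane of the enlarged family. Also $|X_P^i|\leq2+O(\mu)$ and $|\zeta^i|\leq\sqrt2$. This gives (a), and also (b) if $2\eta<\mu$.

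Fix $\mu$, and take $\eta$ so small that $\beta(d)=d$ in $P^{2\eta}$. In $P^{2\eta}\setminus\Sigma^{\delta/2}$ we have $k=1$ locally, so
$$
\xi^i=(\zeta^i\cdot m)m+O(\eta).
$$
Since $\zeta^1=(1-\rho)\nu+\rho(\nu+\tau)$, inequalities \eqref{normals} give $|\zeta^i\cdot m|\leq1-\varepsilon/10$. Hence both assertions of (c) hold in this region for small $\eta$.

In $P^{2\eta}\cap\Sigma^{\delta/2}$ we have $\rho=0$. Using $[dk;m,\nu]=[dk;p,\nu]$ and $p\cdot\nabla k=0$, we find
$$
\xi^i=\big(1-k(1-a^2)\big)\nu+(ka+d\,\partial_\nu k)p,
$$
$$
|\xi^i|^2=1-(1-a^2)\big(2k-k^2-2kad\,\partial_\nu k-d^2(\partial_\nu k)^2\big).
$$
The function $k$ is nonnegative and has bounded second derivatives, so $|\nabla k|^2=O(k)$. The last parenthesis is therefore at least $k(1-O(\eta))\geq0$. This proves (c).
\end{proof}

We can now define the potential. Let $\chi$ be a smooth periodic $\mathcal G$-invariant function with values in $[0,1]$, equal to zero within distance $\eta$ of $\bigcup_{P\in\cP}P$ and to one at distance at least $2\eta$ from this set. Let $\omega:\bR\to[0,1]$ be smooth, periodic, and even, with
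$$
\omega=0\text{ on }[0,\varepsilon/2],\qquad
\omega=1\text{ on }I:=[\varepsilon,1-\varepsilon],\qquad|\omega'|\leq N/\varepsilon.
$$
Set
\begin{equation}\label{W}
h(t)=\tfrac\pi2\sin\pi t,\qquad
W(x,t)=\tfrac12h(t)^2\big(1+24\chi(x)\omega(t)\big).
\end{equation}
Then $h^2\leq2W\leq25h^2$, $|W_t|\leq N$, and $W(x,1-t)=W(x,t)$.

The profile $q(t)=\frac2\pi\arctan e^{-\pi^2t/2}$ satisfies $q'=-h(q)$ and $q(-t)=1-q(t)$. Choose $\lambda_0\geq\varepsilon^{-3}$ with $q(\lambda_0\eta)\leq\varepsilon/2$. Fix $\lambda\geq\lambda_0$, write $J=J_\lambda$, and put
$$
v=q(\lambda s/2),\qquad z_\pm=q(\lambda\nu_\pm\cdot x).
$$
Each of these three functions $w$ satisfies $\chi\,\omega(w)=0$ everywhere. Note also that
\begin{equation}\label{mid}
v\leq\varepsilon,\quad T^{-1}v\geq1-\varepsilon
\qquad\text{if }4\delta\leq s\leq1-4\delta.
\end{equation}
All points of $\{0<s<1\}\setminus\Lambda$ lie in this range.

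Let $\Xi^i(x,t)$ equal $\xi^i(x)$ for $t\in I$ and $\nu$ for $t\in[0,1]\setminus I$. For $w$ with values in $[0,1]$ define the \emph{excess density}
$$
\cE^i[w]=\frac1{2\lambda}|\nabla w|^2+\lambda W(x,w)+h(w)\,\Xi^i(x,w)\cdot\nabla w.
$$
Its last term is the divergence of $\int_0^{w(x)}h(t)\Xi^i(x,t)\,dt$.

\begin{lemma}\label{excess}
(i) $\cE^i[w]\geq0$ and $\cE^i[v]=0$.

(ii) Consider a line through a point outside $\Lambda$. Suppose that either $i=1$ and its direction is $e_1-e_2$, or $i=0$ and its direction is one of $e_1$, $e_1+e_3$, $e_1+e_4$, $e_2+e_3$. For smooth $w$ we have $\cE^i[w]\geq c|\nabla w|$ at all points of the line where $4\delta\leq s\leq1-4\delta$ and $1/4\leq w\leq1/2$.

(iii) For $r\geq1$,
$$
\int_{\bR\times[0,40r]^3}\cE^1[z_\pm]\,dx\leq N\varepsilon r^3.
$$
\end{lemma}

\begin{proof}
We start from
\begin{equation}\label{MM}
\cE^i[w]\geq\big(\sqrt{1+24\chi\omega(w)}-|\Xi^i(x,w)|\big)h(w)|\nabla w|.
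\end{equation}
If $w\in I$ and $x$ is at distance at least $2\eta$ from all $P\in\cP$, the first factor is at least $5-4$. In all other cases $|\Xi^i|\leq1$. Thus $\cE^i[w]\geq0$. For $w=v$ we have $\Xi^i(x,v)=\nu$ and $\nabla v=-\lambda h(v)\nu$, whence $\cE^i[v]=0$.

The line in (ii) avoids $\Sigma^{2\delta}$. By \eqref{MM} we need only consider a point lying in some $P^{2\eta}$. The restriction on $s$ shows that $P$ is not a facet. If $i=1$, then $P$ is not parallel to the line, because the line contains a point outside $P^{2\delta}$. So $m_1\neq m_2$ in this case. For both values of $i$, \eqref{normals} and Lemma \ref{fields}(c) give $|\xi^i|\leq9/10+\varepsilon$. Now (ii) follows from \eqref{MM}.

By the coarea formula, the integral in (iii) equals
$$
\int_0^1h(t)\int_{\{z_\pm=t,\ y\in[0,40r]^3\}}
\big(1-\Xi^1(x,t)\cdot\nu_\pm\big)\,d\mathcal H^3\,dt.
$$
The inner integral is over an area at most $Nr^3$, so the values $t\notin I$ contribute at most $N\varepsilon r^3$. For $t\in I$ the level set is within distance $\eta$ of the hyperplane $\{\nu_\pm\cdot x=0\}\in\cP$. Outside $\Gamma^{2\delta}$ we have $\zeta^1\cdot\nu_\pm=1-\varepsilon/10$, so the integrand there is at most $2\varepsilon$. The part inside $\Gamma^{2\delta}$ is estimated by \eqref{small}.
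\end{proof}

\section{Minimizers on a large torus}

Let $R$ be a large integer. Identify opposite faces of $[-R,R]^4$, and put $v^*=q(\lambda g/2)$ on the resulting torus. We minimize $J$ over the $H^1$ functions $w$ on the torus with $0\leq w\leq1$ whose traces satisfy
\begin{equation}\label{constraint}
\begin{aligned}
w&\leq v^*\quad\text{on }\{x_1=R\}\cup\{x_2=R\},\\
w&\geq v^*\quad\text{on }\{x_3=R\}\cup\{x_4=R\}.
\end{aligned}
\end{equation}
Minimizers exist by the direct method. Truncation to $[0,1]$ does not increase $J$, so they are minimal, and hence smooth, in the open cube $(-R,R)^4$. Put $D=(0,R)^4$, and note that $v^*=v$ in $\bar D$.

\begin{lemma}\label{mono}
There is a minimizer $u$ which is even in each variable and satisfies
\begin{equation}\label{monot}
u(x+e_1)\leq u(x),\qquad u(x)\leq u(x+e_3)
\end{equation}
whenever the points involved are in $D$. The function $1-u\circ\iota$ is a minimizer with the same properties.
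\end{lemma}

\begin{proof}
The identity $J(w\wedge w')+J(w\vee w')=J(w)+J(w')$ shows that the maximum of two minimizers is a minimizer. A minimizer $u$ with the greatest integral is therefore the largest one. In particular it is even in each variable.

For an integer $0<j<2R$, the reflection $x_1\mapsto j-x_1$ preserves $J$ and exchanges the two halves of the torus given by $j/2-R<x_1<j/2$ and $j/2<x_1<j/2+R$. Replace $u$ by the maximum of $u$ and its reflection on the first half, and by their minimum on the second. This preserves $J$ and the integral.

It also preserves \eqref{constraint}. Indeed, $\{x_1=R\}$ is in the second half, and $v^*$ is at least its reflection on the first half. The new function is thus a minimizer with the greatest integral, and so it equals $u$. Hence $u(x_1,y)\geq u(j-x_1,y)$ for $0\leq x_1\leq j/2$.

Given $0<x_1<R-1$, choose an integer $j\in[2x_1,2x_1+1]$. Applying this inequality with $j$ and then with $j+1$ gives
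$$
u(x_1,y)\geq u(j-x_1,y)\geq u(x_1+1,y).
$$
The argument for $x_3$ is the same with maximum and minimum interchanged. Finally, the map $w\mapsto1-w\circ\iota$ preserves $J$, \eqref{constraint}, and \eqref{monot}.
\end{proof}

Below $u$ is any minimizer that is even in each variable and satisfies \eqref{monot}. We want to show that the \emph{first layer}
$$
S=E\cap\{0<s<1\},\qquad\text{where }E=D\cap\{u>1/2\},
$$
is small at all scales.

We use the density estimate of Caffarelli and C\'ordoba \cite{CC} in the following form, which is covered by its extension to quasiminimizers in \cite{FV1}. Suppose that $h^2\leq2W\leq25h^2$ and $|W_t|\leq N$. If $w:B_r\to[0,1]$ is minimal for $J_1$ and $w(0)\geq1/2$, then $|\{w>1/4\}\cap B_r|\geq cr^4$, provided $r$ exceeds an absolute constant.

\begin{lemma}\label{dens}
If $r\geq1$ and $B_{2r}(x)\subset(-R,R)^4$, then
\begin{equation}\label{energy}
J(u;B_r(x))\leq Nr^3,\qquad
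|\{\varepsilon\leq u\leq1/2\}\cap B_r(x)|\leq N\varepsilon r^3.
\end{equation}
If $x\in E$, $|x|\leq R/10$, and $s(x)\geq4$, then
\begin{equation}\label{shadow}
|S\cap B_{2s(x)}(x)|\geq c\,s(x)^3.
\end{equation}
\end{lemma}

\begin{proof}
The first estimate follows by comparing $u$ with $u\wedge Z$, where $Z=1\wedge\lambda(|\cdot-x|-r)^+$ has total energy at most $Nr^3$. It implies the second, since $\lambda W\geq c\lambda\varepsilon^2\geq c/\varepsilon$ on the set in question.

To prove \eqref{shadow}, write $\ell=s(x)\leq2|x|$. Apply the density estimate to $u(x+\cdot/\lambda)$ and use \eqref{energy} to get $|\{u>1/2\}\cap B_{\ell/4}(x)|\geq c\ell^4$. Reflecting points into $\bar D$ does not increase their distance to $x$. Since $u$ is even, $|E\cap B_{\ell/4}(x)|\geq c\ell^4$.

In this ball $\ell/2\leq s\leq3\ell/2$. By \eqref{monot}, the map $x'\mapsto x'+\lfloor s(x')\rfloor e_3$ takes almost all of $E\cap B_{\ell/4}(x)$ into $S\cap B_{2\ell}(x)$. It is made up of at most $2\ell$ translations, and \eqref{shadow} follows.
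\end{proof}

By a \emph{barrier} we mean a Lipschitz function $V:\bR^4\to[0,1]$ that is nonincreasing in $x_1$ and satisfies $V\geq v$. When forming $Tu$ in $\bar D$, we set $u=0$ for $x_1>R$. For a barrier $V$ put
$$
\tilde u=u\wedge(Tu\vee V),\qquad H(t)=\int_0^th(t')\,dt',
$$
and define
$$
A^i(V)=\int_{D\cap\{V<u\leq T^{-1}V\}}\cE^i[u]\,dx,\qquad
C^i(V)=\int_{D\cap\{Tu\leq V<u\}}\cE^i[V]\,dx,
$$
$$
F(V)=\int_{\partial D\cap\{x_2=0\}}\big(H(u)-H(\tilde u)\big)\,d\mathcal H^3.
$$
The function $\tilde u$ is obtained by lowering by one step the part of the interface that lies above the barrier.

\begin{lemma}\label{master}
Let $V$ be a barrier, $1\leq\ell\leq R$, and $V=1$ at all points of $D$ with $y\notin[0,\ell]^3$. Then
\begin{equation}\label{mast}
A^1(V)+\tfrac12F(V)\leq C^1(V)+N\varepsilon\ell^2.
\end{equation}
If $V=1$ on the faces $x_3=0$ and $x_4=0$ of $D$, then $A^0(V)\leq C^0(V)$.
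\end{lemma}

\begin{proof}
We have $u(R,y)\leq v(R,y)\leq V(R-1,y)$, so $Tu\vee V\in H^1(D)$. Since $u\wedge v\leq\tilde u\leq u$, the even extension of $\tilde u$ satisfies \eqref{constraint}. Minimality and the divergence theorem give
\begin{equation}\label{div}
0\geq\int_D\big(\cE^i[u]-\cE^i[\tilde u]\big)dx
+\int_{\partial D}\int_{\tilde u}^{u}h(t)\,\Xi^i(x,t)\cdot\mathbf n\,dt\,d\mathcal H^3,
\end{equation}
where $\mathbf n$ is the inner normal.

The function $\tilde u$ equals $u$ on $\{u\leq V\}$, $V$ on $\{Tu\leq V<u\}$, and $Tu$ on $\{V<Tu\}$. By periodicity, its excess on the last set equals the excess of $u$ on $D\cap\{u>T^{-1}V,\ x_1>1\}$. Since $\cE^i\geq0$ and $T^{-1}V\geq V$, the volume integral in \eqref{div} is at least $A^i(V)-C^i(V)$.

On $\partial D$ we have $\xi^i=\zeta^i$. Thus the first two components of $\Xi^i$ are at least $1/2$ there, and the last two are nonpositive. It follows that the faces $x_1=0$, $x_3=R$, $x_4=R$ contribute nonnegative amounts, and the face $x_2=0$ contributes at least $F(V)/2$. On the faces $x_1=R$ and $x_2=R$ we have $u\leq V$, so $\tilde u=u$.

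On the faces $x_3=0$ and $x_4=0$ only the points with $V<1$ contribute. This proves the last assertion of the lemma.

It remains to bound the contribution of these two faces when $i=1$. We have $Tu\leq\tilde u\leq u$, so the intervals $(\tilde u,u)$ at the points $x+je_1$, $j=0,1,\dots$, are disjoint. By periodicity, the loss on $x_3=0$ is at most
$$
\int_{(0,1)\times(0,\ell)^2}\int_0^1h(t)\,|\Xi^1_3(x_1,x_2,0,x_4,t)|\,dt\,dx_1dx_2dx_4.
$$
Here $|\Xi_3^1|$ equals $(1-\rho)/2$ for $t\in I$ and $1/2$ otherwise. By \eqref{small} the integral is at most $N\varepsilon\ell^2$. The face $x_4=0$ is treated in the same way.
\end{proof}

\begin{lemma}\label{hardy}
Let $1\leq r\leq R/2$, and let $V$ be a barrier equal to $v$ on $\bR\times[0,r]^3$. Then
$$
|S\cap B_r|\leq Nr\big(A^1(V)+F(V)\big)+N\varepsilon r^3.
$$
\end{lemma}

\begin{proof}
Join each $x\in(S\cap B_r)\setminus\Lambda$ to $x^*=(x_1+x_2,0,x_3,x_4)$ by a segment, and let $X$ be the set of the endpoints $x^*$. By \eqref{small},
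$$
|S\cap B_r|\leq r\area(X)+N\varepsilon r^3.
$$
Along each segment $s$ is constant, $V=v$, and \eqref{mid} holds.

If $u(x^*)\leq1/4$, then $u$ passes from $1/2$ to $1/4$ on the segment. The points where it takes these values belong to $\{V<u\leq T^{-1}V\}$. By Lemma \ref{excess}(ii) and Fubini's theorem, such endpoints fill an area at most $NA^1(V)$.

Now let $u(x^*)>1/4$. At the points $x^*+je_1$, $j\geq0$, we have $V\leq\varepsilon$, and therefore
$$
H(u)-H(\tilde u)\geq H(u\vee\varepsilon)-H(Tu\vee\varepsilon).
$$
The sum of the right-hand sides over $j$ is at least $H(1/4)-H(\varepsilon)\geq c$. The sets $X+je_1$ are disjoint, because $0<s<1$ on $X$. Hence these endpoints fill an area at most $NF(V)$.
\end{proof}

\section{A conditional estimate of the first layer}\label{seccond}

Put $\alpha(r)=r^{-3}|S\cap B_r|$.

\begin{theorem}\label{step}
There are absolute constants $c_0,N_0>0$ such that, if
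$$
1/\varepsilon\leq r\leq R/2000,\qquad \alpha:=\alpha(1000r)\leq c_0,
$$
then $\alpha(r)\leq N_0(\alpha^{4/3}+\varepsilon)$.
\end{theorem}

The assumptions of this theorem are in force throughout the section. If $|x|<200r$, then $B_{2s(x)}(x)\subset B_{1000r}$. In view of \eqref{shadow}, we can choose $c_0$ so that
\begin{equation}\label{height}
s\leq r/10\quad\text{on }E\cap B_{200r}.
\end{equation}

The first lemma estimates the cost of localizing a barrier. Let $\sigma(y)$ have Lipschitz constant at most $2$, and suppose that
$$
Y:=\{y\in(0,\infty)^3:0<\sigma(y)<r\}\subset[0,40r]^3.
$$
Let $L(y)\geq0$ be a Lipschitz function with $L\leq40r$ on $Y$. Put
$$
V_0=q\big(\lambda(s-L)/2\big),\qquad Z_t=1\wedge\lambda(\sigma-t)^+,
$$
$$
Y_0=\{y\in Y:L(y)<r,\ x_2<x_3+x_4+r\}.
$$

\begin{lemma}\label{wall}
There is $t\in(0,r/2)$ such that, for $i=0,1$,
$$
\int_{D\cap\{Tu\vee V_0\leq Z_t<u\}}\cE^i[Z_t]\,dx
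\leq\frac Nr\,\big|S\cap(\bR\times Y_0^{r/2})\big|+N\varepsilon r^2.
$$
\end{lemma}

\begin{proof}
Almost everywhere $\cE^i[Z_t]\leq N\lambda1_{\{0<Z_t<1\}}$, and $\partial_tZ_t=-\lambda$ where $0<Z_t<1$. Averaging over $t$, we find a value for which the integrals are at most
$$
\frac Nr\int_YM(y)\,dy,\qquad M(y)=\int_0^R\big(u-(Tu\vee V_0)\big)^+dx_1.
$$

Let $a(y)=(x_3+x_4+L(y)-x_2)^+$. For $x_1<a(y)$ bound the integrand of $M$ by $1-V_0$, and for $x_1>a(y)$ bound it by $u-Tu$. This gives
\begin{equation}\label{column}
M(y)\leq N/\lambda+\int_{a(y)}^{a(y)+1}u(x_1,y)\,dx_1.
\end{equation}
Since $V_0\geq v$, the same estimate holds with $L$ replaced by zero in $a(y)$. We use that version when $y\in Y_0$.

All the unit segments occurring in \eqref{column} lie in $B_{200r}$, and their union has volume at most $Nr^3$. By \eqref{energy}, the part of the union outside $E$ contributes at most $N\varepsilon r^3$ to $\int_YM$. If $y\notin Y_0$, then $s\geq r$ on the segment, which therefore misses $E$ by \eqref{height}. If $y\in Y_0$ and $x_2\leq x_3+x_4$, the segment lies in $\{0<s<1\}$, so its intersection with $E$ is in $S$.

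The remaining segments meet $E$ inside
$$
E_0=E\cap\{0<x_1<1,\ s>0,\ y\in Y_0\}.
$$
The part of $E_0$ with $s<4$ has volume at most $Nr^2\leq N\varepsilon r^3$. Cover the other part by the balls $B_{2s(x)}(x)$ centered at its points. By \eqref{height} their radii are at most $r/5$. Choose a disjoint subfamily whose fivefold enlargements still form a cover. Each enlarged ball meets $\{0<x_1<1\}$ in volume at most
$$
Ns(x)^3\leq N|S\cap B_{2s(x)}(x)|,
$$
where we used \eqref{shadow}. Summing over the subfamily completes the proof.
\end{proof}

Next we obtain a superlinear improvement away from the faces $x_3=0$ and $x_4=0$.

\begin{lemma}\label{improve}
We have
$$
|S\cap\{r\leq x_3,x_4\leq17r\}|\leq N(\alpha^{4/3}+\varepsilon)r^3.
$$
\end{lemma}

\begin{proof}
Apply Lemma \ref{wall} with $L=0$ and
$$
\sigma=\max(x_2-38r,\ x_3-38r,\ x_4-38r,\ r-x_3,\ r-x_4).
$$
The barrier $V=v\vee Z_t$ equals $v$ on $\{\sigma\leq0\}$, and equals one on the faces $x_3=0$ and $x_4=0$. Since $\cE^0[v]=0$, Lemmas \ref{master} and \ref{wall} give
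$$
A^0(V)\leq C^0(V)\leq N(\alpha+\varepsilon)r^2.
$$
By \eqref{energy}, the set $S_1=D\cap B_{200r}\cap\{0<s<1,\ u>1/4\}$ satisfies
$$
|S_1|\leq N(\alpha+\varepsilon)r^3.
$$

Let
$$
G=\{x\in S\setminus\Lambda:\ x_1>1,\ r\leq x_3,x_4\leq17r\}.
$$
It differs from the set in the statement by volume at most $N\varepsilon r^3$. We estimate its projections along four directions.

Take $x\in G$. If $p$ is one of $e_1+e_3$, $e_1+e_4$, $e_2+e_3$, consider the segment $x+[0,r]p$, on which $s$ is constant. If $p=e_1$, consider the segment of $x+\bR p$ on which $4\delta\leq s\leq1-4\delta$. All four segments lie in $D\cap B_{200r}\cap\{\sigma\leq0\}$, and \eqref{mid} holds on them.

Either a segment is contained in $S_1$, or $u$ passes from $1/2$ to $1/4$ along it. By Lemma \ref{excess}(ii) and Fubini's theorem, the projection of $G$ along each of the first three directions has area at most
$$
N\big(A^0(V)+|S_1|/r\big)\leq N(\alpha+\varepsilon)r^2.
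$$
In the same way, the projection along $e_1$ has area at most
$$
N\big(A^0(V)+|S_1|\big)\leq N(\alpha+\varepsilon)r^3.
$$

The four directions form a basis. By the Loomis--Whitney inequality \cite{LW}, $|G|^3$ is at most $N$ times the product of the four areas. Thus $|G|\leq N(\alpha+\varepsilon)^{4/3}r^3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{step}]
Put
$$
\psi(y)=\tfrac25\max(x_4-2x_3,\ x_3-2x_4),\qquad L=(\psi-2r)^+,
$$
$$
\sigma=\max(x_3+x_4-15r,\ x_2-20r).
$$
If $y\in Y_0$, then $x_3+x_4<16r$ and $x_2<17r$. Hence $\sigma>0$ forces $x_3+x_4>15r$. Together with $\psi<3r$, this gives $x_3,x_4>5r/2$. Therefore $Y_0^{r/2}\subset\{r\leq x_3,x_4\leq17r\}$. By Lemmas \ref{wall} and \ref{improve}, there is $t\in(0,r/2)$ with
\begin{equation}\label{cost1}
\int_{D\cap\{Tu\vee V_0\leq Z_t<u\}}\cE^1[Z_t]\,dx\leq N(\alpha^{4/3}+\varepsilon)r^2.
\end{equation}

For integers $b\in[r,2r]$ consider
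$$
K_\pm(b)=\int_{D\cap\{Z_t<1\}\cap\{Tu\leq T^bz_\pm<u\}}\cE^1[T^bz_\pm]\,dx.
$$
After translation by $be_1$, this becomes the integral of $\cE^1[z_\pm]$ over a subset of $\bR\times[0,40r]^3$ on which $x-be_1\in D$ and
$$
u(x-(b-1)e_1)\leq z_\pm(x)<u(x-be_1).
$$
By \eqref{monot}, these subsets are disjoint for different $b$. Lemma \ref{excess}(iii) now gives $\sum_b(K_+(b)+K_-(b))\leq N\varepsilon r^3$. So we can fix $b$ with
\begin{equation}\label{cost2}
K_+(b)+K_-(b)\leq N\varepsilon r^2.
\end{equation}

Take the barrier $V=v\vee T^bz_+\vee T^bz_-\vee Z_t$, and observe that
$$
v\vee T^bz_+\vee T^bz_-=q\big(\lambda(s-(\psi-b)^+)/2\big)\geq V_0.
$$
Almost everywhere $\cE^1[V]$ is the excess density of one of the four functions at which the maximum is attained. Since $\cE^1[v]=0$, estimates \eqref{cost1} and \eqref{cost2} yield
$$
C^1(V)\leq N(\alpha^{4/3}+\varepsilon)r^2.
$$
By \eqref{mast} with $\ell=40r$, the same bound holds for $A^1(V)+F(V)$. On $\bR\times[0,r]^3$ we have $\sigma<0$ and $\psi<b$, so $V=v$ there. The assertion follows from Lemma \ref{hardy}.
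\end{proof}

\section{Proof of Theorem \ref{pde}}\label{secpde}

Apply Lemma \ref{master} with $V=v$ and $\ell=R$. Since $C^1(v)=0$, Lemma \ref{hardy} gives $|S\cap B_{R/2}|\leq N\varepsilon R^3$. Hence there is an absolute constant $N_1\geq2N_0$ such that
\begin{equation}\label{all}
\alpha(r)\leq N_1\varepsilon
\end{equation}
for $R/2000\leq r\leq R/2$. Take $\varepsilon$ so small that $N_1\varepsilon\leq c_0$ and $(N_1\varepsilon)^{4/3}\leq\varepsilon$. Then Theorem \ref{step} carries \eqref{all} from $1000r$ to $r$. By induction, \eqref{all} holds for all $r\in[1/\varepsilon,R/2]$.

Put $r_0=1/\varepsilon$. If $x\in E$, $|x|\leq R/10$, and $s(x)\geq r_0$, then \eqref{shadow} and \eqref{all} imply
$$
c\,s(x)^3\leq|S\cap B_{5|x|}|\leq N\varepsilon|x|^3.
$$
For $\varepsilon$ small in terms of $\theta$, this gives $s(x)\leq\theta|x|$. By evenness and continuity, the first inequality in \eqref{trapu} holds in $B_{R/10}$. Applying the same argument to $1-u\circ\iota$ and using $g\circ\iota=-g$, we get the second. Our choices of $W$, $r_0$, and $\lambda_0$ depend only on $\theta$.

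Now let $R\to\infty$ with $\lambda$ fixed. By interior elliptic estimates, a subsequence of the minimizers converges in $C^2_{\rm loc}$. The limit, again denoted by $u$, is minimal, smooth, and even in each variable. It satisfies \eqref{trapu} and
\begin{equation}\label{growth}
J_\lambda(u;B_r)\leq Nr^3,\qquad r\geq1.
\end{equation}

Suppose that $u(\cdot+k)-u$ does not change sign for some $k\ne0$. This function is odd under $x\mapsto-k-x$, so it vanishes and $k$ is a period of $u$. By evenness, each $2k_le_l$ is then a period. Choose $l$ with $k_l\neq0$.

If $l\leq2$, translating far along $e_l$ and using \eqref{trapu} shows that $u\leq1/2$ everywhere. Then $u=1/2$ on $\{g\leq-\theta|x|-r_0\}$. The volume of this set in $B_r$ grows like $r^4$, which contradicts \eqref{growth}. The case $l\geq3$ is symmetric. \qed

\section{Proof of Theorem \ref{geom}}\label{secgeom}

With $W$ as in \eqref{W}, put
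$$
\gamma(x)=\int_0^1\sqrt{2W(x,t)}\,dt=\int_0^1h(t)\sqrt{1+24\chi(x)\omega(t)}\,dt.
$$
This function is smooth and periodic, and $1\leq\gamma\leq5$.

We use the Modica--Mortola theorem for potentials depending on $x$ (see \cite{Mod}, \cite{Bo}). Let $B$ be a ball and $\lambda_j\to\infty$. If functions $w_j$ with values in $[0,1]$ converge to $1_U$ in $L^1(B)$, then
$$
\liminf_jJ_{\lambda_j}(w_j;B)\geq P_\gamma(U;B).
$$
Moreover, for each $U$ of finite perimeter in $B$ there is such a sequence with $J_{\lambda_j}(w_j;B)\to P_\gamma(U;B)$.

Let $u_j$ be the functions of Theorem \ref{pde} for $\lambda_j\to\infty$. By \eqref{growth}, the functions $H(u_j)$ are bounded in $BV_{\rm loc}$ and $h(u_j)\to0$ in $L^2_{\rm loc}$. After passing to a subsequence, $u_j\to1_\Omega$ in $L^1_{\rm loc}$ for some set $\Omega$ of locally finite perimeter.

To check that $\Omega$ is minimal, let $\Omega'$ agree with $\Omega$ outside a compact subset of $B_r$. We may assume that the perimeter of $\Omega$ does not charge $\partial B_r$. Fix $r'>r$, and take $w_j\to1_{\Omega'}$ with $J_{\lambda_j}(w_j;B_{r'})\to P_\gamma(\Omega';B_{r'})$. For $r<t<(r+r')/2$ let $Z=1\wedge\lambda_j(|x|-t)^+$ and
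$$
\tilde w_j=(u_j\wedge w_j)\vee(u_j\wedge Z)\vee(w_j\wedge(1-Z)).
$$
This function equals $w_j$ where $Z=0$ and $u_j$ where $Z=1$. In the shell $\{0<Z<1\}$ it lies between $u_j$ and $w_j$, and at each point it equals one of $u_j,w_j,Z,1-Z$. The average over $t$ of its energy in the shell is therefore at most
$$
\frac N{r'-r}\Big(\frac{J_{\lambda_j}(u_j;B_{r'})+J_{\lambda_j}(w_j;B_{r'})}{\lambda_j}
+\int_{B_{r'}\setminus B_r}|u_j-w_j|\,dx\Big),
$$
which tends to zero. Choosing a suitable $t$ and using the minimality of $u_j$, we get
$$
J_{\lambda_j}(u_j;B_r)\leq J_{\lambda_j}(w_j;B_{r'})+o(1).
$$
Let $j\to\infty$ and then $r'\downarrow r$. The result is $P_\gamma(\Omega;B_r)\leq P_\gamma(\Omega';B_r)$.

Minimizing boundaries in smooth Riemannian manifolds of dimension at most seven are smooth (see \cite{Sim}). So we may take $\Omega$ open with smooth boundary. The inclusions \eqref{trap} follow from \eqref{trapu}.

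The set $\Omega$ is symmetric in each coordinate. If $\Omega$ and $\Omega+k$ were nested for some $k\neq0$, then, as in Section \ref{secpde}, a nonzero multiple of some $e_l$ would be a period of $\Omega$. This is incompatible with \eqref{trap}.

Finally, suppose that a component $M$ of $\partial\Omega$ lies in a slab $\{|p\cdot x|<K\}$, where $|p|=1$. The current $\partial\Omega$ minimizes mass, and so does its component $M$. Hence the two open sets into which $M$ divides $\bR^4$ are minimal. By the standard density estimate for minimal sets, each occupies volume at least $cr^4$ in balls of radius $r$ centered on $M$. Neither can be contained in the slab.

It follows that the two half-spaces outside the slab lie on different sides of $M$, and every line parallel to $p$ meets $M$. Take a unit vector $p'\perp p$ in the $(x_1,x_2)$-plane. Then $M$ contains points $x=jp'+O(1)$ with $j\to\infty$, and at these points $g(x)\geq j-O(1)$. Since $\theta<1$, this contradicts \eqref{trap}. \qed

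\section{Comments on the rotation vector and the dimension}

The solution in Theorem \ref{pde} is bounded, that is, its rotation vector is zero. Any rational rotation vector $m/j$, where $m\in\bZ^n$ and $j\geq1$ is an integer, can be obtained from it. The function $(u+m\cdot x)/j$ is minimal for the periodic potential $j^{-2}W(x,jt-m\cdot x)$, since the two energies differ by a constant factor and a null Lagrangian. It stays within bounded distance of $m\cdot x/j$, and it crosses its translate by the integer vector $(je_1,m_1)$.

The dimension enters through Lemma \ref{hardy}. The gain $F(V)$ comes from the face $x_2=0$, which is parallel to the translation $T$. The opposite bound, obtained through $\iota$, needs a second pair of variables for the same purpose. If either pair is replaced by a single variable, the corresponding gain disappears. Thus our method gives no information about (Q) for $n=3$.

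\end{document}
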